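# Finitely presented simple rings, Boone–Higman embeddings, and GLₙ(ℚ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every computable associative algebra over a finitely generated field embeds in a finitely presented simple algebra. The same construction embeds every computable Lie algebra in a finitely presented simple Lie algebra. It embeds every finitely generated semigroup with solvable word problem in a finitely presented congruence-free monoid, and every such group in a finitely presented simple Kazhdan group. We also show that a concrete group of invertible integro-differential operators is finitely presented and contains $\mathrm{GL}_n(\mathbb Q)$ for all $n$, as requested by Bridson and de la Harpe.

## 1. Introduction

### Previous results

Problem 14.10 of the Kourovka Notebook asks for explicit, natural, finitely presented groups containing $\mathbb Q$ and $\mathrm{GL}_n(\mathbb Q)$. Belk, Hyde and Matucci [BHM] solved it for $\mathbb Q$, and asked for a natural finitely presented group whose centre contains $\mathbb Q$. For $\mathrm{GL}_n(\mathbb Q)$, Mikaelian has shown how to carry out Higman's embedding explicitly (see [BHM]). The request for a natural example is listed as open in [BBMZ, Problem 2.7].

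Behind these questions lies the problem of Boone and Higman [BH]: is solvability of the word problem always explained by an embedding in a finitely presented simple object? For groups, this was proved in OpenAI's 2026 preprints [O1], even with a target of type $F_\infty$ [O2]. The proof in [O1] uses a simple subalgebra of a finitely presented algebra that is not required to be simple, and it obtains simplicity from twisted Brin–Thompson groups.

For other structures, the best general results I know obtain simplicity and finite presentation in different objects. They include the semigroup theorem of [BH], the theorems of Evans, Mandelberg and Neff [EMN], Bokut's embeddings in simple algebras [Bo], and Belyaev's embeddings in finitely presented algebras [Bel]. See also [BBMZ, §3.3].

Chatterji and Kassabov [CK] embedded finitely generated recursively presented groups in finitely presented Kazhdan groups with a weak substitute for simplicity. Fournier-Facio, Sauer and Schesler [FSS] have since shown that higher Brin–Thompson groups are Kazhdan.

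### New results

Throughout, $k$ is a finitely generated field, such as $\mathbb F_q$ or $\mathbb Q$. Associative algebras are unital and nonzero. *Central simple* means simple with centre $k$, with no restriction on dimension.

A $k$-algebra is *computable* if it has a finite or countable basis and an algorithm that expands products of basis elements in that basis. For a finitely generated algebra, this means that linear dependence is decidable. If in addition $k$ is finite, it is just solvability of the word problem.

**Theorem A.** *Every computable associative $k$-algebra embeds in a $k$-algebra $R$ with all of the following properties.*

1. *$R$ is central simple, and is finitely presented as a ring and as a $k$-algebra.*
2. *The Lie algebra $R/k$ is finitely presented and simple.*
3. *The multiplicative monoid of $R$ is finitely presented. If $k=\mathbb F_2$, it is congruence-free.*
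4. *The group $R^\times$ is finitely presented and has property (T), and $R^\times/k^\times$ is simple.*

**Corollary B.**

1. *A finitely generated associative $k$-algebra is computable if and only if it embeds in a finitely presented central simple $k$-algebra.*
2. *Every computable Lie algebra over $k$ embeds in a finitely presented simple Lie algebra.*
3. *A finitely generated semigroup has solvable word problem if and only if it embeds in a finitely presented congruence-free monoid.*
4. *A finitely generated group has solvable word problem if and only if it embeds in a finitely presented simple group with property (T).*

Our proof uses neither [O1] nor Higman's embedding theorem, so it includes an independent proof of the Boone–Higman conjecture. Property (T) for the twisted groups in [O1] would give a second route to part 4. We make no claim about type $F_\infty$.

One ingredient is a concrete ring. Let $S=\{1,2,3\}\times\mathbb N$, and let $J$ be the monoid of injections $S\to S$ that are eventually a translation on each of the three rays. Let $\Omega_{\mathbb Q}$ be the ring of operators on $\mathbb Q[x_i:i\in S]$ generated by:

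- multiplication by $x_i$, and division by $x_i$ with the remainder discarded;
- $\partial/\partial x_i$ and $\int_0^{x_i}$;
- for $j\in J$, the substitution $x_i\mapsto x_{j(i)}$, and the reverse substitution that sends $x_{j(i)}$ to $x_i$ and all other variables to $0$.

**Theorem C.** *The group $\Omega_{\mathbb Q}^\times$ is finitely presented, has property (T), and is simple modulo its centre $\mathbb Q^\times$. It contains $\mathrm{GL}_n(\mathbb Q)$ for every $n$, acting in one variable on the span of $1,x,\dots,x^{n-1}$ and fixing the higher powers. The unit group of $\Omega_{\mathbb Q}[\varepsilon]/(\varepsilon^2)$ is finitely presented, with centre $\mathbb Q^\times\times\mathbb Q$.*

### Notation and quoted results

A *dual family* in a ring consists of elements $v_i,v_i^*$ with $v_i^*v_j=\delta_{ij}$. It is a *Leavitt family* if also $\sum v_iv_i^*=1$. The star is only notation.

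For a finite set $\Sigma$ with $|\Sigma|\ge2$, let $L_{\mathbb Z}(\Sigma)$ and $L_k(\Sigma)$ be the universal ring and $k$-algebra on a Leavitt family indexed by $\Sigma$. They contain dual families of every finite size. For a word $w$, we write $v_w$ for the corresponding product, $v_w^*$ for its evident left inverse, and $\bar w$ for the reversed word.

We use Bergman's diamond lemma [Ber], the fact that two-stack automata accept all recursively enumerable languages, and the following results.

- **Density.** If $c_1,\dots,c_r$ are linearly independent in a central simple algebra, there are $u_l,v_l$ with $\sum_l u_lc_iv_l=\delta_{i1}$. Tensor products of central simple algebras are central simple.
- $L_k(\Sigma)$ is central simple (see [Le]).
- Houghton's group $H_3$, the group of bijections in $J$, is finitely presented [Br].
- If $R$ is a finitely presented ring, the Steinberg group $\mathrm{St}_4(R)$ is finitely presented [KM, Theorem 3], and the elementary group $\mathrm E_4(R)$ has property (T) [EJ].
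- For a $k$-algebra $R$, the universal central extension of $\mathfrak{sl}_5(R)$ has kernel $HC_1(R)$ [KL]. This extension is finitely presented if $R$ is [ZZ, Theorem 1.1].
- If $R$ is central simple and infinite-dimensional, the Lie algebra $[R,R]/(k\cap[R,R])$ is simple [He].

## 2. A simple algebra with one family of relations

The first lemma follows the method of [Bo].

**Lemma 1.** *A computable $k$-algebra $A$ embeds in a central simple $k$-algebra $C$ in which every element is a word in three fixed elements $p,y,q$. The set of triples of words with $w_1+w_2=w_3$ in $C$ is recursively enumerable.*

*Proof.* Take a computable basis $1,a_1,a_2,\dots$ of $A$. In the free algebra on $p,q,y,z,a_1,a_2,\dots$, order words by length and then lexicographically. Start with the rewriting rule $pq\to0$ and the rules expanding each $a_ia_j$ in the basis.

Enumerate the elements $f_1,f_2,\dots$ of the free algebra. At stage $n$, reduce $f_n$ by the existing rules to an irreducible element $f$. If $f\ne0$, let $w$ be its leading word. Choose $N$ larger than $|w|$ and than the lengths of all existing left sides, and add the relations
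$$py^Nz\,f\,zy^Nq=1,\qquad py^Nq=f.$$
Regard them as rules with left sides $py^Nzwzy^Nq$ and $py^Nq$. Let $C$ be the quotient by all these relations.

We claim that the only ambiguities are the words $a_ia_ja_l$, which resolve by associativity of $A$. Every left side other than $a_ia_j$ begins with $p$, ends with $q$, and contains no $a_ia_j$. Suppose that occurrences of two such left sides $W,W'$ meet, with exponents $N,N'$ and with $W$ starting no later than $W'$.

If they start together, they belong to the same rule. Otherwise $W=py^Nzwzy^Nq$, and the prefix $py^{N'}$ of $W'$ lies inside $w$. Then $N'<N$, so $W'$ comes from an earlier stage and $|W'|<N$. Hence $W'$ cannot reach the final $q$ of $W$, and so lies inside $w$. This contradicts the irreducibility of $w$.

The irreducible words therefore form a basis of $C$, and $A$ embeds. The added relations make $C$ simple and express every element as a word in $p,y,q$. Multiplication by $y$ or $z$, on either side, preserves irreducibility. So the normal form of a central element commutes with $y$ and $z$ in the free algebra, and is a scalar. The construction is effective, which gives the last assertion. ∎

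**Lemma 2.** *$C$ embeds in a central simple $k$-algebra $E$ that contains dual families of every finite size and has the form*
$$E=\widetilde E/\big(\alpha\,\pi(w)\,\beta:\ w\in\Delta^*\big).$$
*Here $\widetilde E$ is a finitely presented ring, $\alpha,\beta\in\widetilde E$, $\Delta$ is a finite alphabet, and $\pi:\Delta^*\to\widetilde E$ is a monoid homomorphism.*

*Proof.* Let $F=\mathbb Z\langle p,y,q\rangle$. The trinomials $w_1+w_2-w_3$ that vanish in $C$ span the kernel of $F\to C$. Indeed, modulo their span every element of $F$ is a single word, and a word $w$ with value $0$ is itself the trinomial $w+w-w$.

Encode each such trinomial as the word $w_1w_2w_3$ over three disjoint copies of $\{p,y,q\}$. Take a nondeterministic two-stack automaton that accepts exactly the reversals of these words, starting and finishing with empty stacks, with one initial and one final state. Each transition reads a letter, pushes a symbol, or pops a specified symbol. Let $\Delta$ be the set of transitions. Let $\Gamma$ be the stack alphabet together with an unused symbol $\bot$, and put
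$$\widetilde E=F\otimes L_{\mathbb Z}(\Gamma)\otimes L_{\mathbb Z}(\Gamma).$$

To a transition $\sigma$ from state $i$ to state $j$, assign a matrix $\pi(\sigma)$ of $3\times3$ blocks, indexed by the states, whose only nonzero block is in position $(j,i)$.

- If $\sigma$ reads a letter from the $l$th copy, this block is diagonal, with that letter in position $l$ and $1$ in the other two positions.
- If $\sigma$ pushes or pops $\gamma$, the block is $v_\gamma I$ or $v_\gamma^*I$, using the Leavitt factor of that stack.

Let $\beta$ be the column with block $(v_\bot\otimes v_\bot)(1,1,1)^T$ at the initial state and zeros elsewhere. Let $\alpha$ be the row with block $(v_\bot^*\otimes v_\bot^*)(1,1,-1)$ at the final state and zeros elsewhere. Then $\alpha\pi(\sigma_m)\cdots\pi(\sigma_1)\beta$ is the encoded trinomial if $\sigma_1,\dots,\sigma_m$ is an accepting run, and is $0$ otherwise.

Using a dual family $\lambda_i$ in $\widetilde E$, replace matrices, rows and columns by the elements $\sum\lambda_im_{ij}\lambda_j^*$, $\sum m_j\lambda_j^*$ and $\sum\lambda_im_i$. This does not change these products. The resulting quotient is $E=C\otimes_kL_k(\Gamma)\otimes_kL_k(\Gamma)$. ∎

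## 3. Finite presentation without losing simplicity

This section is the core of the paper.

**Proposition 3.** *$E$ embeds in a central simple $k$-algebra $P$ that is finitely presented as a ring.*

### Construction

Suppose that $E$ is generated as a ring by $g$ elements. Let $\Sigma=\Delta\sqcup\Theta\sqcup\{\sharp\}$, where $\Theta$ has $g+3$ letters, two of which are called $0$ and $1$. Put
$$D=E\otimes_kL_k(\Sigma)\otimes_kL_k(\Sigma),$$
and denote the two Leavitt families by $a_\sigma$ and $b_\sigma$.

Let $D_a$ be generated by $E$ and all $a_\sigma,a_\sigma^*$, and let $E[a]=\bigoplus_uEa_u\subset D_a$. Define $D_b$ and $E[b]$ likewise. The algebras $D,D_a,D_b$ are central simple. Fix a dual family $(\lambda_\sigma)_{\sigma\in\Sigma}$ in $E$.

The ring $D_a$ is generated by $g+1$ elements. To see this, list the $a_\sigma,a_\sigma^*$ as $c_i$, take a dual family $\mu_i$ in $E$, and adjoin the single element $\sum\mu_ic_i$ to $E$. The same holds for $D_b$. We can therefore choose monoid homomorphisms
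$$\rho:(\Delta\sqcup\Theta)^*\to D_b,\qquad \pi:(\Delta\sqcup\Theta)^*\to D_a$$
whose images span $D_b$ and $D_a$ additively. We require that $\pi$ extend the map of Lemma 2, that $\rho(0)=\pi(0)=0$, and that $\rho(1)=\pi(1)=1$.

Let $P$ be the $k$-algebra obtained from $D$ by adjoining $X,Z,U,V$ subject to the following relations. For $\sigma\ne\sharp$,
$$Ua_\sigma=\rho(\sigma)U,\quad Ua_\sharp=1,\qquad Vb_\sigma=\pi(\sigma)V,\quad Vb_\sharp=1.\tag{1}$$
For $\sigma\in\Delta$ and $\theta\in\Theta$,
$$Zb_\sigma=Z\lambda_\sigma,\qquad Zb_\theta=U\lambda_\theta+V,\qquad Zb_\sharp=0,\tag{2}$$
$$Xa_\sigma=Xb_\sigma,\qquad Xa_\theta=Z\lambda_\sharp,\qquad Xa_\sharp=\alpha V\beta.\tag{3}$$
Finally,
$$Xb_\sharp=0.\tag{4}$$

Informally, $U$ and $V$ evaluate arbitrary programs, so no new relation can be imposed on them. The element $X$ compresses the relations of $E$ into the single relation (4). The element $Z$ lets us recover every input to $X$ that (4) does not kill.

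### $P$ is finitely presented

Start from the finitely presented ring $\widetilde E\otimes L_{\mathbb Z}(\Sigma)\otimes L_{\mathbb Z}(\Sigma)$. Adjoin $X,Z,U,V$ and impose (1)–(4) with lifted coefficients, using the lifts of $\alpha$, $\beta$ and $\pi(\Delta)$ from Lemma 2. Require also that the four new generators commute with lifts of finitely many field generators of $k$.

For $w\in\Delta^*$, relation (3) gives $Xa_{\bar w}=Xb_w$. Hence
$$0=Xb_\sharp a_{\bar w}a_\sharp=Xa_\sharp b_wb_\sharp=\alpha Vb_wb_\sharp\beta=\alpha\pi(w)\beta .$$
So all the relations of $E$ hold. The new generators then commute with all of $k$, and this finitely presented ring is $P$.

### $P$ is nonzero

Let $\Xi$ be the set of infinite sequences over $\Sigma$ that are eventually $\sharp$. Then $D$ acts on $W=E\otimes k\Xi\otimes k\Xi$, where $a_\sigma$ and $b_\sigma$ prepend $\sigma$ to the first and second sequence respectively.

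Decomposing a sequence at its first $\sharp$, define
$$Ua_{w\sharp}v=\rho(w)v,\qquad Vb_{w\sharp}v=\pi(w)v\qquad(v\in W).$$
Decomposing instead at its first letter outside $\Delta$, define, for $w\in\Delta^*$,
$$Zb_{w\theta}v=(U\lambda_\theta+V)\lambda_{\bar w}v,\qquad Zb_{w\sharp}v=0,$$
$$Xa_{w\theta}v=Z\lambda_\sharp b_{\bar w}v,\qquad Xa_{w\sharp}v=\alpha V\beta b_{\bar w}v.$$
Relations (1)–(3) hold by construction. Relation (4) holds because $Zb_{\bar w\sharp}=0$ and $\alpha\pi(\bar w)\beta=0$. Thus $P\neq0$, and the simple algebra $D$ embeds in $P$.

### $P$ is simple

Let $P_n$ be the span of the products containing at most $n$ of the letters $X,Z,U,V$. Thus $P_0=D$, and we put $P_{-1}=0$. For $n\geq1$, call $x\in P_n$ *reduced* if, modulo $P_{n-1}$, it is a sum of terms
$$rXeb_u\ \ (u\notin\Delta^*\sharp\Sigma^*),\qquad rZea_u,\qquad rUeb_u,\qquad rVea_u,\tag{5}$$
where $r\in P_{n-1}$, $e\in E$ and $u\in\Sigma^*$.

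**Claim 1.** *Let $x\in P_n$ with $n\ge1$. Then $xa_ub_v$ is reduced for all sufficiently long $u,v$. For $i,j\in\{0,1\}$ and all large $m$, the element $xa_i^mb_j^m$ has a reduced expression with no $X$-terms or $Z$-terms, with no $U$-terms if $i=0$, and with no $V$-terms if $j=0$.*

Modulo $P_{n-1}$, the element $x$ is a sum of terms $rGd$ with $G\in\{X,Z,U,V\}$ and $d\in D$. Right multiplication by long words removes all starred letters from $d$.

Now apply (1)–(3) as long as possible, with $X,U$ reading the $a$-word and $Z,V$ reading the $b$-word. Each application shortens the word being read while keeping $G$, or replaces $G$ by letters later in the list $X,Z,U,V$, or lands in $P_{n-1}$. So the process terminates. The excluded $X$-terms vanish, since $Xb_{w\sharp}=Xb_\sharp a_{\bar w}=0$ for $w\in\Delta^*$.

Given a reduced expression, multiplying by $a_i$ and reducing removes the $X$-terms. Doing the same with $b_j$ then removes the $Z$-terms. From then on, $U$-terms produce only $U$-terms, and $V$-terms only $V$-terms. A factor $a_0$ kills reduced $U$-terms, and a factor $b_0$ kills reduced $V$-terms. This proves Claim 1.

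Let $I$ be a proper ideal of $P$. Then $I\cap P_0=0$. We assume that $I\cap P_{n-1}=0$ and prove that $I\cap P_n=0$.

Put $Q=P_{n-1}/P_{n-2}$. For $\xi=\sum r_i\otimes d_i\in Q\otimes_kD$, write
$$G[\xi]=\sum r_iGd_i\in P_n/P_{n-1}.$$
Let $\bar I$ be the image of $I\cap P_n$ in $P_n/P_{n-1}$. It is a right $D$-submodule.

**Claim 2.** *If $\eta\in Q\otimes E[b]$ and $U[\eta]\in\bar I$, then $\eta=0$. The same holds for $V$ and $Q\otimes E[a]$.*

Write $\eta=\sum r_i\otimes e_i$ with the $e_i\in E[b]$ linearly independent. Choose $x=x_0+\sum r_iUe_i\in I$ with $x_0\in P_{n-1}$.

For any $m$, the elements $e_ib_0^m$ are still independent. By density in $D_b$, there are words $w_l$ and elements $f_l\in D_b$ with
$$\sum_l\rho(w_l)\,e_ib_0^m\,f_l=\delta_{i1}.$$
Put $d=\sum_lf_la_{w_l\sharp}$. By (1), we have $Ue_ib_0^md=\delta_{i1}$ and $UD_bd\subset D$. Since $Ua_1=U$, for every $j\geq0$ we get
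$$xa_1^jb_0^md=x_0a_1^jb_0^md+r_1\in I\cap P_{n-1}=0.\tag{6}$$

If $n\ge2$, take $j=m$ large. Claim 1 gives $x_0a_1^mb_0^m\in P_{n-2}+P_{n-2}UE[b]$, so (6) gives $r_1\in P_{n-2}$.

If $n=1$, grade $D$ by $\deg a_\sigma=1$, $\deg a_\sigma^*=-1$ and $\deg D_b=0$. For fixed $m$ and large $j$, the two summands in (6) have no degree in common, so $r_1=0$.

The same argument applies to every $r_i$, so $\eta=0$. Exchanging $a$ and $b$ gives the statement for $V$. This proves Claim 2.

**Claim 3.** *If $X[\xi]+Z[\zeta]+U[\eta]+V[\omega]\in\bar I$ is a sum of terms (5), then $\xi=\zeta=\eta=\omega=0$.*

*Case (a): $\xi=\zeta=0$.* Right multiplication by $b_0$ gives $U[\eta b_0]\in\bar I$. Claim 2 gives $\eta=0$, and then $\omega=0$.

*Case (b): $\xi=0$.* Right multiplication by $b_0$ gives a reduced expression $U[\eta']+V[\zeta]\in\bar I$. By case (a), $\zeta=0$, and then case (a) applies to the original element.

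*General case.* Multiply by $a_0b_0$. This kills $U[\eta]$ and $V[\omega]$. It turns $Z[\zeta]$ into $V[\zeta a_0]$, because $Ua_ua_0\in D$ for every word $u$.

For an $X$-term $rXeb_u$, the restriction in (5) lets us write $u0=w\theta v$ uniquely with $w\in\Delta^*$ and $\theta\in\Theta$. Then
$$rXeb_u\,a_0b_0=rZb_{w\theta v}\lambda_\sharp e=r(U\lambda_\theta+V)\lambda_{\bar w\sharp}\,e\,b_v.$$
After reducing the $V$-terms, we obtain $U[\Phi\xi]+V[\omega']\in\bar I$, where
$$\Phi(r\otimes eb_u)=r\otimes\lambda_{\theta\bar w\sharp}\,e\,b_v .$$
No word $\theta\bar w\sharp$ is a proper prefix of another, so the elements $\lambda_{\theta\bar w\sharp}$ form a dual family. Hence $\Phi$ is injective. Case (a) gives $\xi=0$, and case (b) completes the proof of Claim 3.

Now let $x\in I\cap P_n$. By Claims 1 and 3, $xa_ub_v\in I\cap P_{n-1}=0$ for all $u,v$ of some large length $m$. Therefore
$$x=\sum_{|u|=|v|=m}xa_ub_vb_v^*a_u^*=0.$$
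By induction $I=0$, so $P$ is simple.

Finally, let $z\in P$ be central. Repeated use of Claim 1 gives $za_0^mb_0^m\in D$ for large $m$. Multiplying on the left by $(a_0^*)^m(b_0^*)^m$ gives $z\in D$, so $z\in k$. This proves Proposition 3. ∎

## 4. The ring of operators

Call a ring $R$ *flasque* if it has a Leavitt family $s_0,s_1$ and a unital endomorphism $\psi$ with
$$\psi(r)=s_0rs_0^*+s_1\psi(r)s_1^*\qquad(r\in R).\tag{7}$$
These are Wagoner's infinite sum rings [Wa]. Such a ring satisfies $R\cong M_n(R)$ for all $n\geq 1$. Call a nonzero flasque ring *purely infinite* if for each $r\ne0$ there are $x,y$ with $xry=1$.

Let $k_0$ be a prime field. For $k_0=\mathbb Q$, put $\Omega=\Omega_{\mathbb Q}$. For $k_0=\mathbb F_p$, define $\Omega$ in the same way on $\mathbb F_p[x_i:i\in S]$, omitting derivatives and integrals.

**Proposition 4.** *$\Omega$ is a finitely presented, flasque, purely infinite ring with centre $k_0$. For every $k_0$-algebra $B$ and every nonzero $y\in B\otimes\Omega$, there are $u,v\in\Omega$ with $uyv=c\otimes1\ne0$.*

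*Proof.* **A finite presentation.** Let $H=H_3$ and $o=(1,0)$. Let $\iota\in J$ shift the first ray by one and fix the others, so that its image is $S\setminus\{o\}$. Let $\tau$ be the transposition of $o$ and $\iota o$. For $\gamma\in H$, let $\gamma^+$ be the permutation that fixes $o$ and satisfies $\gamma^+\iota=\iota\gamma$. The map $\gamma\mapsto\gamma^+$ is an isomorphism from $H$ onto the stabilizer of $o$.

Write $e=1-xx^*$. In characteristic $p$, let $T=\mathbb F_p\langle x,x^*\mid x^*x=1\rangle$. In characteristic $0$, let
$$T=\mathbb Z\langle x,x^*,h^{\pm1}\mid x^*x=1,\ hx=x(h+1),\ x^*h=(h+1)x^*,\ he=e\rangle .$$
Let $\widetilde\Omega$ be the ring generated by $H$, $T$, $s$ and $t$, subject to the following relations for $\gamma\in H$ and $u,u'\in T$:
$$\gamma^+u=u\gamma^+,\qquad u(\tau u'\tau)=(\tau u'\tau)u,$$
$$ts=1,\quad st=e,\quad\tau s^2=s^2,\quad s\gamma=\gamma^+s,\quad su=(\tau u\tau)s.$$
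It suffices to impose these on generators, so $\widetilde\Omega$ is finitely presented. The first line is the usual device for presenting permutational wreath products [Co].

Map $x,x^*$ to multiplication and division by $x_o$, and map $h$ to $(\partial/\partial x_o)\circ x_o$. Let $H$ permute the variables, and map $s,t$ to the two substitutions associated with $\iota$. The relations hold. Since $\partial/\partial x_o=hx^*$ and $\int_0^{x_o}=xh^{-1}$, we obtain a surjection $\widetilde\Omega\to\Omega$.

**Computation rules in $\widetilde\Omega$.** For $u\in T$ and $i=\gamma o$, the element $u_i=\gamma u\gamma^{-1}$ is well defined. Elements with different indices commute, because $H$ is 2-transitive.

Write $j\in J$ as $\gamma\iota^m$, and put $\sigma_j=\gamma s^m$. Here $\gamma$ is determined up to a permutation of $o,\dots,\iota^{m-1}o$. The adjacent transpositions of these points fix $s^m$, since $s^a\tau s^{m-a}=s^m$ for $a\le m-2$. So $\sigma_j$ is well defined. The relations give
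$$\sigma_j\sigma_l=\sigma_{jl},\qquad\sigma_ju_i=u_{j(i)}\sigma_j,\qquad tx_o=0,\qquad tx_{\iota i}=x_it.$$
The last two identities use $t=te$. If $i\notin j(S)$, we can write $j=\gamma\iota l$ with $\gamma o=i$. Then $es=s$ gives
$$e_i\sigma_j=\sigma_j,\qquad x_i^*\sigma_j=0,\qquad h_i\sigma_j=\sigma_j.$$

In characteristic $0$, we have $hx^{n-1}s=nx^{n-1}s$. Thus $t(x^*)^{n-1}h^{-1}x^{n-1}s$ is an inverse of the integer $n\ge1$, and $\widetilde\Omega$ is a $\mathbb Q$-algebra. Also $h+m$ has inverse $(x^*)^mh^{-1}x^m$ for $m\geq0$. So the localized polynomial ring
$$\mathcal F=\mathbb Q[h_i,(h_i+m)^{-1}:i\in S,\ m\ge0]$$
maps to $\widetilde\Omega$. In characteristic $p$, put $\mathcal F=\mathbb F_p$.

A *monomial* is an element $x^\mu\sigma_jf$, where $\mu:S\to\mathbb N$ has finite support, $j\in J$ and $f\in\mathcal F$. By the rules above, products of monomials are monomials.

**Removing the letters $x_i^*$ and $t$.** Let $0\ne y\in B\otimes\widetilde\Omega$. Write it as a $B$-combination of products of monomials and letters $x_i^*,t$. In one such product, consider the last of these letters and the monomial $x^\mu\sigma_jf$ that follows it. Let $i$ be the index of the letter, with $i=o$ for $t$.

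If $\mu_i>0$ or $i\notin j(S)$, the letter times the monomial is zero or a monomial. Otherwise write $i=j(l)$, and choose $\gamma$ with $\gamma o=l$. Since
$$1=x_lx_l^*+(\gamma s)(t\gamma^{-1}),$$
one of $yx_l$ and $y\gamma s$ is nonzero. Replacing $y$ by that element brings us to the previous case.

By induction on the total number of these letters, we may assume that
$$y=\sum_{(\mu,j)}x^\mu\sigma_jf_{\mu,j},\qquad f_{\mu,j}\in B\otimes\mathcal F,$$
where the pairs $(\mu,j)$ are distinct and some $f_{\mu',j'}$ is nonzero.

**Isolating one term.** Take a finite set $K\subset S$ containing the indices of all variables in the $f_{\mu,j}$. Choose $l\in J$ with image $S\setminus K$, and put $v=x^\nu\sigma_l$ with $\nu\in\mathbb N^K$. Then
$$yv=\sum f_{\mu,j}(\nu+1)\otimes x^{\mu+j\nu}\sigma_{jl},$$
where $j\nu$ is the pushforward of $\nu$, and $f(\nu+1)$ means evaluation at $h_i=\nu_i+1$.

For each $(\mu,j)\ne(\mu',j')$, choose an index $i$ as follows. If $j=j'$, take $i$ with $\mu_i\ne\mu_i'$. Otherwise take $i=j'(i')$ with $j(i')\ne j'(i')$. Enlarge $K$ to contain the preimages of $i$ under $j$ and $j'$. Then $i$ lies outside the images of $jl$ and $j'l$, and $(\mu+j\nu)_i$ and $(\mu'+j'\nu)_i$ are different affine functions of $\nu$.

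Since $\mathbb N^K$ is Zariski dense in $\mathbb Q^K$, we can choose $\nu$ so that all these pairs of exponents differ and $f_{\mu',j'}(\nu+1)\ne0$.

If $i\notin jl(S)$, left multiplication by $x_i^ne_i(x_i^*)^n$ fixes $x^\kappa\sigma_{jl}$ when $\kappa_i=n$, and kills it otherwise. So a product of these commuting idempotents kills every term of $yv$ except the one indexed by $(\mu',j')$. As $x^{\mu'+j'\nu}\sigma_{j'l}$ is left invertible, we obtain $uyv=c\otimes1\ne0$ for some $u$.

Taking $B=k_0$ shows that every nonzero $y\in\widetilde\Omega$ satisfies $uyv=1$ for some $u,v$. In particular $\widetilde\Omega$ is simple, so $\widetilde\Omega=\Omega$.

**Centre and flasqueness.** An operator that commutes with all $x_i^*$ sends $1$ to a constant. If it also commutes with all $x_i$, it is a scalar.

Finally, let $M$ be the polynomial ring. Identify $M=k_0[x_o]\otimes sM$ with $k_0[x_o]\otimes M$, and put $\psi(r)=1\otimes r$. Then
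$$\psi(u_i)=u_{\iota i},\qquad\psi(\gamma)=\gamma^+,\qquad\psi(s)=\tau s,\qquad\psi(t)=t\tau,$$
so $\psi$ preserves $\Omega$. Equation (7) holds with $s_0=s$, $s_0^*=t$, $s_1=x_o$ and $s_1^*=x_o^*$. ∎

## 5. Unit groups

**Proposition 5.** *Let $R$ be flasque and purely infinite. Then $\mathrm{St}_4(R)\to\mathrm{GL}_4(R)$ is an isomorphism, and $\mathrm{GL}_4(R)$ is simple modulo its centre.*

Khanh [Kh] proved such an isomorphism for the binary Leavitt algebra over $\mathbb F_2$. Step 1 below is an Eilenberg swindle, and a related corner computation appears in [O1].

**Lemma 6.** *Let $R$ be as in Proposition 5.*

1. *For $c_1,\dots,c_m\in R$, there are a left invertible $p$ and a right invertible $q$ with $qc_ip=0$ for all $i$.*
2. *For $g_1,\dots,g_m\in\mathrm{GL}_n(R)$, there is a column $u$ such that every entry of every $g_iu$ is left invertible.*

*Proof.* For part 1, suppose that $p,q$ work for $i<m$. If $qc_mp\ne0$, choose $x,y$ with $xqc_mpy=1$, and replace $p,q$ by $pys_0$ and $s_1^*xq$.

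For part 2, it suffices to make $v_1u,\dots,v_mu$ left invertible for any given nonzero rows $v_i$. Suppose inductively that $y_iv_iu=1$ for $i<m$.

If $v_mu\neq0$, choose $x,z$ with $xv_muz=1$. Then $uz$ works.

If $v_mu=0$, choose a column $u'$ with $v_mu'$ left invertible. Apply part 1 to the elements $y_iv_iu'$ for $i<m$, and choose $z$ with $qz=1$. Then $uz+u'p$ works. ∎

*Proof of Proposition 5.* Write $x_{ij}(r)$ for the Steinberg generators and $e_{ij}(r)$ for their matrices. Put
$$x_{*l}(u)=\prod_{i\ne l}x_{il}(u_i),\qquad x_{l*}(v)=\prod_{i\ne l}x_{li}(v_i).$$
The Steinberg relations show that a word avoiding the index $l$, with matrix $g$, conjugates these elements to $x_{*l}(gu)$ and $x_{l*}(vg^{-1})$. In particular, such a word is central if $g=1$.

Let $G'$ be generated by the $x_{ij}(r)$ with $i,j\ge2$. Let $G_1=x_{1*}(R^3)\,G'$, the subgroup generated by the $x_{ij}(r)$ with $j\neq1$.

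**Step 1: $G_1$ maps injectively.** Suppose that $ts=1$. For $i\ge2$, the element
$$g_i=x_{i1}(s)\,x_{1i}(-t)\,x_{i1}(s)\,x_{i1}(-1)\,x_{1i}(1)\,x_{i1}(-1)$$
has, in the coordinates $(i,1)$, matrix and inverse
$$\begin{pmatrix}s&st-1\\0&t\end{pmatrix},\qquad\begin{pmatrix}t&0\\st-1&s\end{pmatrix}.$$
Hence $g_2g_3g_4$ conjugates $x_{ij}(r)$ to $x_{ij}(srt)$ for all $i,j\ge2$.

Let $w$ be a word in the generators of $G'$ with trivial matrix. Write $w^\phi$ for the result of applying a map $\phi$ to its coefficients, and put $c_i(r)=s_irs_i^*$.

Generators with coefficients in $c_0(R)$ commute with those with coefficients in $c_1(R)$. This is immediate from the relations except for opposite roots, where one first writes $x_{ij}(r)=[x_{il}(r),x_{lj}(s_0s_0^*)]$ for $r\in c_0(R)$. So (7) gives
$$w^\psi=w^{c_0}\,w^{c_1\circ\psi}.$$
The element $w^\psi$ has trivial matrix and avoids the index $1$, so it is central. It therefore equals its conjugate $w^{c_1\circ\psi}$. Thus $w^{c_0}=1$, and its conjugate $w$ is trivial. So $G'$ maps injectively, and hence so does $G_1$.

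**Step 2: the kernel is trivial.** A column of length at least two with a left invertible entry can be moved to the first basis vector by elementary operations. Call a column *good* if all its entries are left invertible.

For a good column $u=(u_1,u')\in R\times R^3$, choose a row $z$ with $zu'=u_1-1$, and define the coset
$$\mathcal T(u)=x_{1*}(z)\,x_{*1}(u')\,G_1 .$$
To see that this is independent of $z$, we need $x_{*1}(-u')x_{1*}(z)x_{*1}(u')\in G_1$ whenever $zu'=0$. Conjugating by $G'$, we may assume that $u'=(1,0,0)^T$, so that $z=(0,z_3,z_4)$. The element is then a product of generators $x_{1j}$ and $x_{2j}$ with $j\geq3$, as required.

We claim that $g\mathcal T(u)=\mathcal T(gu)$ whenever $g$ is a generator and both $u$ and $gu$ are good. This is immediate for $g=x_{1j}(r)$ and for $g\in G'$. For $g=x_{i1}(r)$, pick $j\notin\{1,i\}$ and $c$ with $cu_j=u_1-1$. Then
$$
\begin{aligned}
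x_{i1}(r)\,x_{1j}(c)\,x_{*1}(u')\,G_1
&=x_{1j}(c)\,x_{ij}(rc)\,x_{i1}(r)\,x_{*1}(u')\,G_1\\
&=x_{1j}(c)\,x_{i1}(ru_1)\,x_{*1}(u')\,G_1=\mathcal T(gu).
\end{aligned}
$$

Let $w$ be a product of generators with trivial matrix. By Lemma 6, some good column $u$ stays good as the letters of $w$ are applied in turn. Then $w\mathcal T(u)=\mathcal T(u)$, so $w$ is conjugate into $G_1$. Step 1 gives $w=1$.

**Step 3: surjectivity.** Let $g\in\mathrm{GL}_n(R)$ with $n\ge2$. Choose $u$ such that $u$ and $gu$ are good. After multiplication on both sides by elementary matrices, $g$ then fixes the first basis vector. By induction, $\mathrm{GL}_4(R)$ is generated by $\mathrm E_4(R)$ and the matrices $d(a)=\mathrm{diag}(1,1,1,a)$ with $a\in R^\times$. These matrices normalize $\mathrm E_4(R)$.

The matrix of $g_4$ conjugates $d(a)$ to $d(sat+1-st)$. By (7),
$$\psi(a)=(s_0as_0^*+s_1s_1^*)(s_0s_0^*+s_1\psi(a)s_1^*).$$
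So $d(\psi(a))\equiv d(a)d(\psi(a))$ modulo $\mathrm E_4(R)$, and $d(a)\in\mathrm E_4(R)$.

**Step 4: simplicity.** Let $N$ be a normal subgroup containing a noncentral element $g$. Since $R$ is simple, the commutator relations show that it suffices to find some $e_{ij}(r)\ne1$ in $N$. If $g$ is diagonal, some commutator $[g,e_{ij}(r)]$ will do.

Otherwise $g_{lm}\ne0$ for some $l\ne m$. Choose $i\ne l$ and $j\ne i$, and take $p,q$ from Lemma 6 with $qg_{ji}p=0$. The commutator $[g,e_{il}(p)]$ is nontrivial because $pg_{lm}\ne0$. It fixes the row with $q$ in position $j$ and zeros elsewhere. Elementary operations move this row to $(1,0,0,0)$, so $N$ contains a nontrivial matrix
$$\begin{pmatrix}1&0\\c&g'\end{pmatrix}.$$
If $g'\ne1$, its commutator with a suitable $e_{i1}(1)$ is a nontrivial matrix of the same form with $g'=1$. So assume that $g'=1$ and $c_i\neq0$. A commutator with $e_{ji}(1)$, where $j\notin\{1,i\}$, now gives $e_{j1}(c_i)\in N$. ∎

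**Proof of Theorem C.** We have $\Omega_{\mathbb Q}^\times\cong\mathrm{GL}_4(\Omega_{\mathbb Q})$, whose centre consists of the central scalars. The first sentence of the theorem follows from Propositions 4 and 5, together with [KM] and [EJ]. The embedding of $\mathrm{GL}_n(\mathbb Q)$ is
$$(g_{ab})_{0\le a,b<n}\longmapsto\sum_{a,b}g_{ab}\,x^ae(x^*)^b+x^n(x^*)^n .$$

Steps 1–3 used only flasqueness and part 2 of Lemma 6. Both pass to the finitely presented ring $\Omega_{\mathbb Q}[\varepsilon]/(\varepsilon^2)$, since left invertibility can be checked modulo $\varepsilon$. Its unit group is therefore finitely presented, with centre $(\mathbb Q[\varepsilon]/(\varepsilon^2))^\times\cong\mathbb Q^\times\times\mathbb Q$. ∎

## 6. Proof of Theorem A

Embed the given algebra in $P$, using Lemmas 1 and 2 and Proposition 3. Let $k_0$ be the prime field of $k$, and put
$$R=P\otimes_{k_0}\Omega=P\otimes_{\mathbb Z}\Omega .$$

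### The algebra and the group

The ring $R$ is finitely presented and flasque, with $k$-linear $\psi$, and its centre is $k$. It is also finitely presented as a $k$-algebra. Indeed, it is the quotient of $k\otimes_{\mathbb Z}R$ by the relations $\kappa\otimes1=1\otimes\kappa$ for finitely many field generators $\kappa$ of $k$.

By Proposition 4, a nonzero element of $R$ can be multiplied on both sides to give $c\otimes1\ne0$. As $P$ is simple, $\sum u_lcv_l=1$ for some $u_l,v_l\in P$. With a dual family $\lambda_l$ in $\Omega$, we get
$$\Big(\sum u_l\otimes\lambda_l^*\Big)(c\otimes1)\Big(\sum v_l\otimes\lambda_l\Big)=1.$$
So $R$ is purely infinite, and part 1 follows. Since $R\cong M_4(R)$, part 4 follows from Proposition 5, [KM] and [EJ].

### The Lie algebra

Modulo $[R,R]$, equation (7) reads $\psi(r)\equiv r+\psi(r)$. Hence $R=[R,R]$, and $\mathfrak{sl}_5(R)=\mathfrak{gl}_5(R)\cong R$.

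Consider the $k$-space generated by bilinear symbols $\langle a,b\rangle$, subject to
$$\langle a,b\rangle=-\langle b,a\rangle,\qquad\langle ab,c\rangle=\langle a,bc\rangle+\langle b,ca\rangle .$$
The kernel of $\langle a,b\rangle\mapsto[a,b]$ on this space is $HC_1(R)$. The relations give
$$\langle s_ias_i^*,s_ibs_i^*\rangle=\langle a,b\rangle+\langle s_i,[a,b]s_i^*\rangle,\qquad\langle s_0as_0^*,s_1bs_1^*\rangle=0.$$
So (7) yields $\psi_*=\mathrm{id}+\psi_*$ on $HC_1(R)$, and $HC_1(R)=0$.

By [KL] and [ZZ], the Lie algebra $R$ is finitely presented. One further relation gives $R/k$, which is simple by [He]. This proves part 2.

### The monoid is finitely presented

Take a Leavitt family $v_1,v_2,v_3$ in $R$, and use it to identify $R$ with $M_3(R)$. Put $e_{ij}(r)=1+v_irv_j^*$ and $p_{ij}=v_iv_i^*+v_jv_j^*$. Let $G_{ij}\cong\mathrm{GL}_2(R)\cong R^\times$ be the block subgroup on the coordinates $i,j$. It is finitely generated.

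Let $M$ be the monoid generated by the finitely presented group $R^\times$ and symbols $v_i,v_i^*,p_{12},p_{23}$, subject to the following relations, all of which hold in $R$:
$$gv_3=v_3,\quad gp_{12}=p_{12}g\qquad(g\in G_{12}),$$
$$v_1^*g=v_1^*,\quad gp_{23}=p_{23}g\qquad(g\in G_{23}),$$
$$v_1^*p_{12}=v_1^*,\qquad p_{23}v_3=v_3,\qquad p_{12}p_{23}=v_2v_2^*,$$
and $\varpi v_i=v_{\varpi(i)}$ and $v_i^*\varpi^{-1}=v^*_{\varpi(i)}$ for the six permutation matrices $\varpi$. Finitely many of these relations suffice.

In $M$, the element $[r]=v_i^*e_{ij}(r)v_j$ does not depend on the choice of $i\ne j$. Moreover,
$$
\begin{aligned}
[r][r']&=v_1^*\,e_{12}(r)\,p_{12}p_{23}\,e_{23}(r')\,v_3=v_1^*\,e_{12}(r)\,e_{23}(r')\,v_3\\
&=v_1^*\,e_{23}(r')\,e_{13}(rr')\,e_{12}(r)\,v_3=[rr'].
\end{aligned}
$$
Add the relation $[1]=1$, and a relation $y=[y]$ for each of the finitely many generators $y$. These also hold in $R$. The map $r\mapsto[r]$ is now a surjective homomorphism, and the natural map to $R$ is a left inverse for it. So the resulting finitely presented monoid is $(R,\cdot)$.

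### The monoid is congruence-free when $k=\mathbb F_2$

Suppose that a congruence $\sim$ identifies distinct elements $a,b$. Multiplying on both sides, we may assume that $a-b=1$. By symmetry we may also assume that $a\ne0$.

Choose $x_0,y$ with $x_0ay=1$. Both $x=x_0$ and $x=x_0+1-ayx_0$ satisfy $xay=1$. At least one satisfies $xy\neq0$, because if $x_0y=0$ then the second choice gives $xy=y$. For that choice, $1\sim c$, where $c=xby=1-xy\ne1$.

If $c\ne0$, then $c$ is not central. The ring $R\cong M_2(R)$ is generated by idempotents, so $fc(1-f)\ne0$ for some idempotent $f$. This nonzero element is congruent to $f(1-f)=0$, and pure infiniteness gives $1\sim0$. If $c=0$, we already have $1\sim0$. In either case the congruence is universal. This proves part 3, and completes the proof of Theorem A. ∎

### Proof of Corollary B

For the embeddings, apply Theorem A to the following algebras.

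1. The given associative algebra.
2. The enveloping algebra $U(\mathfrak g)$. By Poincaré–Birkhoff–Witt, it is computable and $\mathfrak g\cap k=0$.
3. The semigroup algebra over $\mathbb F_2$, with an identity adjoined.
4. The group algebra over $\mathbb F_2$.

The converses in parts 3 and 4 are Kuznetsov's argument. Equalities are recursively enumerable. So are inequalities, because two elements differ exactly when identifying them collapses all the generators.

For the converse in part 1, linear dependence in a finitely presented central simple algebra is recursively enumerable. By density, so is linear independence. Hence a computable basis of any finitely generated subalgebra can be selected from the words in its generators. ∎
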